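\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{enumerate}
\usepackage{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem*{MT}{Main Theorem}
\newtheorem*{MA}{Main Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Gr}{\mathrm{Gr}}
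\newcommand{\Lie}{\mathscr{L}}
\newcommand{\im}{\operatorname{im}}

\begin{document}
\title[A Darboux--Weinstein theorem around singular transversals]{A Darboux--Weinstein theorem for Poisson structures around singular transversals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an analytic Poisson structure is determined around a subspace $P$ by its values at the points of $P$, provided that $P$ is transverse to the symplectic leaves outside a set of complex codimension three. The subspace may be singular, the Poisson structure may vanish at points of it, and the result is equivariant for compact groups. It fails in codimension two and in the smooth category. As applications, we show that a non-free Hamiltonian action satisfying this codimension condition is determined around the zero level by the moment map and the reduced bracket, and we obtain linearization theorems around Lagrangian submanifolds and around zeros. We also prove an existence theorem and a Lefschetz theorem for Poisson germs.
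\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $(M,\pi)$ be a real-analytic Poisson manifold of dimension $m$. Let $P\subset M$ be the zero set of an ideal sheaf $I$, locally generated by analytic functions $y_1,\ldots,y_r$. At each point of $P$, complexification gives two germs of analytic sets:
\begin{itemize}
\item the complex zero set $P_{\C}$ of $y_1,\ldots,y_r$;
\item the \emph{tangency locus} $Z\subset P_{\C}$, where the Hamiltonian vector fields $X_{y_1},\ldots,X_{y_r}$ are linearly dependent.
\end{itemize}
We call $P$ (with its ideal $I$) \emph{$c$-transverse} if, at each of its points, the generators can be chosen so that
\[
Z=\emptyset\qquad\text{or}\qquad \dim Z\leq m-r-c.
\]
For a submanifold, this says that $P_{\C}$ is transverse to the symplectic leaves outside a subset of codimension $c$. Nothing is required of $\pi$ at the points of $Z$.

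\begin{MT}
Let $\pi$ and $\pi'$ be analytic Poisson structures on $M$, and let $P$ be $3$-transverse for $\pi$. If $\pi'\equiv\pi \bmod I$, then there is an analytic Poisson diffeomorphism between neighborhoods of $P$,
\[
\Phi:(U,\pi)\longrightarrow (U',\pi'),\qquad\text{with}\qquad \Phi\equiv\id \bmod I^2.
\]
If a compact Lie group acts analytically on $M$ and preserves $I$, $\pi$ and $\pi'$, then $\Phi$ can be chosen equivariant.
\end{MT}

For a submanifold of a symplectic manifold, this is the Darboux--Weinstein theorem \cite{We71}. Its Poisson versions concern submanifolds which are everywhere transverse to the leaves \cite{We83,FM17,BLM}. Geudens \cite{Ge} allows the vector fields $X_{y_a}$ to have constant rank along $P$, and then determines $\pi$ on the local saturation of $P$. In all these results the rank of the $X_{y_a}$ does not jump. In particular, they do not determine $\pi$ around one of its zeros from a submanifold of positive codimension. The Main Theorem does, and it needs no hypothesis on the isotropy Lie algebra and no Diophantine condition. Its closest relative is Malgrange's singular Frobenius theorem \cite{Ma}, which has the same threshold. It is false for $2$-transverse $P$, and false for smooth Poisson structures (Examples \ref{ex:two} and \ref{ex:smooth}).

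Our starting point is the normal form of Frejlich and M\u{a}rcu\c{t} \cite{FM23}. They show that a proper and infinitesimally free Poisson Hamiltonian space is determined, around the zero level of the moment map, by this level and its Dirac structure. Infinitesimal freeness means that the tangency locus is empty. For analytic actions of compact groups, it can be replaced by a bound on the dimension of this locus.

\begin{theorem}\label{thm:ham}
Let a compact Lie group $G$ act analytically on $(M,\pi)$ by Poisson diffeomorphisms, with analytic equivariant moment map $\mu:M\to\g^*$. Put $P=\mu^{-1}(0)$, and assume that:
\begin{itemize}
\item[(H1)] the points with finite stabilizer are dense in $P$;
\item[(H2)] around each point of $P$, the set of complex zeros of $\mu$ with non-zero stabilizer in $\g_{\C}$ is empty or has dimension at most $\dim M-\dim G-3$.
\end{itemize}
Then the following hold.
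\begin{enumerate}[a)]
\item Let $\pi'$ be another invariant analytic Poisson structure for which the action has moment map $\mu$. If $\pi$ and $\pi'$ induce the same bracket on $P/G$, then they are isomorphic around $P$, by an equivariant analytic diffeomorphism which preserves $\mu$ and fixes $P$ pointwise.
\item If $0$ is a regular value of $\mu$, then the Hamiltonian space is determined around $P$ by the analytic $G$-manifold $P$ and the bracket on $P/G$.
\end{enumerate}
\end{theorem}

In Poisson geometry, a regular level can contain fixed points. For example, b) applies to the action of the maximal torus on $\mathfrak{su}(n)^*$ for $n\geq3$.

A submanifold $P$ is \emph{Lagrangian} if $\pi^{\sharp}(TP^{\circ})=TP\cap\im\pi^{\sharp}$. Smilde \cite{Sm} asks when $\pi$ is linearizable around such a submanifold, and proves this when $\pi$ and $P$ lift suitably to a cosymplectic Lie algebroid. We obtain a criterion which involves only the anchor of the conormal Lie algebroid.

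\begin{corollary}\label{cor:lag}
An analytic Poisson manifold is analytically linearizable around every closed analytic Lagrangian submanifold which is $3$-transverse.
\end{corollary}

Around a zero with isotropy Lie algebra $\fs\ltimes\fr$, with $\fs$ semisimple and $\fr$ the radical, Zung's extension \cite{Zu} of Conn's theorem \cite{Co} linearizes all brackets involving $\fs$. We show that, if the representation $\fr$ is large enough, then the remaining brackets are determined up to isomorphism by the induced bracket on the $\fs$-invariant functions on $\fr^*$ (Proposition \ref{prop:levi}). For an abelian radical, this solves the linearization problem.

\begin{corollary}\label{cor:rank}
Let $\pi$ be a real or complex analytic Poisson germ at a zero, with isotropy Lie algebra $\fs\ltimes\fr$, where $\fs$ is semisimple and $\fr$ is abelian. Assume that the points of $\fr^*_{\C}$ with non-zero stabilizer in $\fs_{\C}$ form a set of codimension at least three. Then the following are equivalent:
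\begin{enumerate}[i)]
\item $\pi$ is analytically linearizable;
\item $\pi$ is formally linearizable;
\item $\pi$ has rank at most $2\dim\fs$ at every point.
\end{enumerate}
\end{corollary}

The last section describes which values along $P$ can be prescribed, and shows that $3$-transverse submanifolds are abundant.

\begin{theorem}\label{thm:exist}
Let $\sigma$ be a germ of an analytic bivector field at a point of $P$, and let $P$ be $4$-transverse for $\sigma$. There is an analytic Poisson germ $\pi\equiv\sigma\bmod I$ if and only if
\begin{equation}\label{eq:constraint}
[\sigma,\sigma]\wedge\sigma^{\sharp}\dd y_1\wedge\cdots\wedge\sigma^{\sharp}\dd y_r\equiv0\mod I.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:lef}
Consider a holomorphic Poisson germ of generic rank at least four, whose zero set has codimension at least three. It is determined up to isomorphism by its values at the points of a generic smooth hypersurface through the base point.
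\end{corollary}

Unlike \cite{FM23}, we do not obtain a closed formula for a local model. The existence theorem is only local, and we do not prove an equivariant version of it.

\subsection*{Conventions}

All objects are real-analytic unless stated otherwise. Statements about germs at a point hold also in the holomorphic category, with the same proofs. The sheaves of functions, forms and multivector fields are $\Oo$, $\Omega^j$ and $\X^j$. We put $X_f=\pi^{\sharp}\dd f=\{f,\cdot\}$, and $\iota_{X_f}\omega=\dd f$ on a symplectic manifold. Two maps satisfy $\Phi\equiv\Psi\bmod I^k$ if they agree on $P$ and $f\circ\Phi-f\circ\Psi\in I^k$ for all germs $f$. For Dirac structures, $\Gr(\pi)$ is the graph of $\pi$, $\Phi^!$ is the pullback, and $\mathcal{R}_B(v+\eta)=v+\eta+\iota_vB$.

We use that a real-analytic manifold embeds analytically in some $\R^N$, and that its coherent sheaves have no higher cohomology (Theorem B) \cite{Ca57,Gr}. In particular, for an action of a compact group there are invariant analytic metrics and tubular neighborhoods.

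\section{Preliminary remarks}\label{sec:prelim}

In this section and the next we work with germs at a point of $P$, which we take to be the origin of coordinates $z=(z^1,\ldots,z^m)$. In this section $\pi$ can be any bivector field.

\begin{MA}
The subspace $P$ is $c$-transverse for $\pi$, where $c\geq3$.
\end{MA}

The forms $\dd y_a$ are independent on $P_{\C}\setminus Z$. Every component of $P_{\C}$ has dimension at least $d:=m-r$, so none lies in $Z$. Hence $P_{\C}$ is a complete intersection of dimension $d$, smooth outside $Z$. By Serre's criterion, $\Oo_P:=\Oo/I$ is normal. Therefore $P_{\C}$ is locally irreducible, and $I$ contains every function which vanishes on $P_{\C}$.

\subsection*{The Koszul complex}

Since $y_1,\ldots,y_r$ is a regular sequence, $\bigoplus_kI^k/I^{k+1}=\Oo_P[y]$. So the elements of
\[
\K^j_k:=I^k\X^j/I^{k+1}\X^j
\]
are the homogeneous polynomials of degree $k$ in $y$ with coefficients in $\X^j/I\X^j$. Let $\xi_a$ be the class of $X_{y_a}$ modulo $I$, and define
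\[
\partial:=\sum_a\xi_a\wedge\frac{\partial}{\partial y_a}:\K^j_k\longrightarrow\K^{j+1}_{k-1}.
\]
Then $\partial^2=0$, and $\partial$ depends only on $\pi$ modulo $I$. By the Leibniz rule,
\begin{equation}\label{eq:symbol}
[\pi,\gamma]\equiv\pm\partial\gamma\mod I^k,\qquad\text{for }\gamma\in I^k\X^j,\ k\geq1,
\end{equation}
with a sign depending only on $j$. We call $\gamma\in\K^j_k$ a \emph{cycle} if
\[
\partial\gamma=0\quad(\text{when }k\geq1),\qquad\qquad \gamma\wedge\xi_1\wedge\cdots\wedge\xi_r=0\quad(\text{when }k=0).
\]

\begin{lemma}\label{lem:functions}
If $H\in I$ and $X_H\in I^k\X^1$, then $H\in I^{k+1}$. In particular, a Casimir which lies in $I$ is zero.
\end{lemma}
\begin{proof}
The $\xi_a$ are independent on a dense subset of $P_{\C}$, so $\partial$ is injective on $\K^0_l$ for $l\geq1$. Apply \eqref{eq:symbol} successively for $l=1,\ldots,k$. The last claim follows from Krull's intersection theorem.
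\end{proof}

\subsection*{Exactness with estimates}

Choose generic linear functions $x=(x_1,\ldots,x_d)$. Then $(x,y):(\C^m,0)\to(\C^m,0)$ is finite, hence flat. So there are germs $e_1,\ldots,e_n$ such that, after complexification,
\begin{equation}\label{eq:free}
\Oo=\bigoplus_i e_i\,\C\{x,y\},\qquad \Oo_P=\bigoplus_i e_i\,\C\{x\}.
\end{equation}
For smooth $P$, we can take $(x,y)$ to be coordinates and $n=1$. In the real case we choose $x$ and the $e_i$ real.

Suppose that $Z\neq\emptyset$. After a linear change of $x$, the set $x(Z)$ meets $\C^c\times\{0\}$ only at the origin. Rescale the coordinates $x_1,\ldots,x_c$, and then the remaining ones by a much larger factor. In this way we arrange that any finitely many given germs are defined over a neighborhood of the closed unit polydisc $\Delta\subset\C^d$, and that $x(Z)$ does not meet the sets
\[
\Delta_i:=\{x\in\Delta\ |\ |x_i|\geq\tfrac12\},\qquad 1\leq i\leq c.
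\]
If $Z=\emptyset$, only the first condition is needed.

For $J\subset\{1,\ldots,c\}$, put $\Delta_J=\Delta\cap\bigcap_{i\in J}\Delta_i$. Using \eqref{eq:free} and the monomials in $y$ and $\partial/\partial z$, we write an element of $\K^j_k$ as a finite list of functions of $x$. Let $\K^j_k(J)$ be the space of such lists of functions holomorphic around $\Delta_J$. These functions have Laurent expansions, and we set
\[
\Big\|\sum_{\nu}f_{\nu}x^{\nu}\Big\|_{\rho}:=\sum_{\nu}|f_{\nu}|\,\rho^{\nu_1+\cdots+\nu_d},\qquad \tfrac12\leq\rho\leq1.
\]
These norms are finite and submultiplicative. The norm of a list is the sum of the norms of its entries. Below, $C$ denotes constants which are independent of $k$ and $\rho$. For example, $\partial$ has norm at most $Ck$ on $\K^j_k(J)$.

\begin{lemma}\label{lem:koszul}
Let $1\leq j\leq c-1$ and $k\geq0$. For every cycle $\gamma\in\K^j_k(\emptyset)$ there is $u\in\K^{j-1}_{k+1}(\emptyset)$ such that
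\[
\partial u=\gamma,\qquad \|u\|_{\rho}\leq\frac{C}{k+1}\|\gamma\|_{\rho}\quad\text{for all }\rho\in[\tfrac12,1].
\]
In the real case, $u$ can be chosen real.
\end{lemma}
\begin{proof}
The $\xi_a$ are independent over $\Delta_i$, and $\Delta_i$ has a basis of Stein neighborhoods. So over $\Delta_i$ there are holomorphic covector fields $\theta^1,\ldots,\theta^r$ along $P_{\C}$ with $\theta^a(\xi_b)=\delta^a_b$. The operators
\[
\kappa:=\sum_ay_a\,\iota_{\theta^a},\qquad N:=\sum_a\xi_a\wedge\iota_{\theta^a}
\]
satisfy $\partial\kappa+\kappa\partial=k+N$ on $\K^{\bullet}_k$. The operator $N$ is a sum of $r$ commuting idempotents, and $\partial$ raises its eigenvalues by one. Thus the eigencomponents of a cycle are $\partial$-closed. For $k=0$, the cycle condition says that the component with eigenvalue $0$ vanishes. So $h_i:=\kappa(k+N)^{-1}$ is defined on cycles $\beta\in\K^{\bullet}_k(J)$, for $i\in J$, and
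\[
\partial h_i\beta=\beta,\qquad\|h_i\beta\|_{\rho}\leq\frac{C}{k+1}\|\beta\|_{\rho}.
\]
If $Z=\emptyset$, the same construction works over $\Delta$, and we are done.

Otherwise, consider the augmented \v{C}ech complex $\check{C}^p=\bigoplus_{|J|=p}\K(J)$, $0\leq p\leq c$. Its differential $\delta$ commutes with $\partial$. Sort the terms of each Laurent series by the set $J_0$ of variables which have a negative exponent. This splits the complex into summands, and the summand $J_0$ is the augmented cochain complex of the simplex with vertex set $\{1,\ldots,c\}\setminus J_0$. If this set is non-empty, we contract the simplex to a vertex. Hence every $\delta$-cocycle of degree $p<c$ has a primitive whose norms are no larger.

Put $w^0=\gamma$ and $w^p=h\,\delta w^{p-1}$ for $1\leq p\leq j$, where $h$ is $h_{\min J}$ on $\K(J)$. Inductively, $\delta w^{p-1}$ is a cycle, and
\[
w^p\in\check{C}^p(\K^{j-p}_{k+p}),\qquad\partial w^p=\delta w^{p-1},\qquad\|w^p\|_{\rho}\leq C(k+1)^{-p}\|\gamma\|_{\rho}.
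\]
We have $\delta w^j=0$, because $\partial$ is injective on $\K^0_{k+j}$. Put $u^j=0$. For $p=j,\ldots,1$, the cochain $w^p-\partial u^p$ is a $\delta$-cocycle of degree $p<c$, so we can choose $u^{p-1}$ with
\[
\delta u^{p-1}=w^p-\partial u^p,\qquad\|u^{p-1}\|_{\rho}\leq C(k+1)^{-p}\|\gamma\|_{\rho}.
\]
Then $\delta\partial u^0=\partial w^1=\delta\gamma$, so $u=u^0$ is a solution. In the real case, take the real parts of its Taylor coefficients.
\end{proof}

\section{The local theorem}

\subsection*{A convergence criterion}

Lemma \ref{lem:koszul} gains a factor $1/(k+1)$ and does not shrink the polydisc. So $\partial$ can play the role of the normal derivative in the Cauchy--Kovalevskaya theorem. We use the coordinates $z$ to regard multivector fields as vector-valued functions. The next result still holds for any bivector field $\pi$.

\begin{proposition}\label{prop:conv}
Let $1\leq j\leq c-1$ and $l\geq2$. Let $F[u]=F(z,u,Du)$ be a first order operator from $\X^{j-1}$ to $\X^j$, where $F$ is an analytic germ at the origin. Assume that:
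\begin{enumerate}[a)]
\item $F[0]\in I^{l-1}\X^j$;
\item $\frac{\dd}{\dd\tau}\big|_{\tau=0}F(z,0,\tau\,\dd y_a\otimes v)\equiv\xi_a\wedge v\bmod I$, for all $a$ and all constant $(j-1)$-vectors $v$;
\item if $u\in I^l\X^{j-1}$ and $F[u]\in I^k\X^j$, with $k\geq1$, then the class of $F[u]$ in $\K^j_k$ is a cycle.
\end{enumerate}
Then the equation $F[u]=0$ has an analytic solution $u\in I^l\X^{j-1}$.
\end{proposition}
\begin{proof}
Write $u=\sum e_iu^i(x,y)$, as in \eqref{eq:free}. Then
\[
Du=\sum_i\Big(\dd e_i\otimes u^i+\sum_be_i\,\dd x_b\otimes\frac{\partial u^i}{\partial x_b}+\sum_ae_i\,\dd y_a\otimes\frac{\partial u^i}{\partial y_a}\Big).
\]
Replace the $u^i$ and their $x$- and $y$-derivatives by independent variables $w=(w_0,w_x,w_y)$. The components of $F$ become elements of $\C\{z,w\}=\bigoplus e_i\,\C\{x,y,w\}$. By a) and b),
\begin{equation}\label{eq:R}
F[u]=\partial u-R[u],\qquad R[u]=R(x,y,u,D_xu,D_yu),
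\end{equation}
where the components of $R$ are convergent series in the ideal $(y,w_0,w_x)+(w_y)^2$. We choose $\Delta$ so that $R$ is holomorphic around $\Delta\times\{0\}$.

We look for $u=\sum_{k\geq l}u_k$, with $u_k\in\K^{j-1}_k(\emptyset)$. Since $l\geq2$, the part $R_k$ of $R[u]$ of degree $k$ in $y$ depends only on the $u_i$ with $i\leq k$. By a), $R_k=0$ for $k<l-1$. Let $k\geq l-1$, and suppose that $\partial u_{i+1}=R_i$ for all $i<k$. Then $F[\sum_{i\leq k}u_i]$ lies in $I^k\X^j$, and its class is $-R_k$. By c), $R_k$ is a cycle. Lemma \ref{lem:koszul} gives $u_{k+1}$ with
\begin{equation}\label{eq:step}
\partial u_{k+1}=R_k,\qquad(k+1)\|u_{k+1}\|_{\rho}\leq C\|R_k\|_{\rho}.
\end{equation}
This defines a formal solution.

To prove convergence, we use the norms of Nagumo \cite{Na},
\[
|f|_k:=\sup_{1/2\leq\rho<1}(1-\rho)^k\|f\|_{\rho}.
\]
They satisfy $|fg|_{k+k'}\leq|f|_k|g|_{k'}$ and $|f|_{k+1}\leq|f|_k$. For a power series $f$ and $\rho<\rho'$, we have $\|\partial f/\partial x_b\|_{\rho}\leq\|f\|_{\rho'}/(\rho'-\rho)$. Taking $\rho'=\rho+(1-\rho)/(k+1)$ gives
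\[
|\partial f/\partial x_b|_{k+1}\leq3(k+1)|f|_k,\qquad k\geq1.
\]
For a series $f=\sum f_k$, with $f_k$ of degree $k$ in $y$, put $\widehat{f}(s)=\sum|f_k|_ks^k$. Write $\ll$ for coefficientwise inequality, so that $\widehat{fg}\ll\widehat{f}\,\widehat{g}$. Define
\[
A(s):=\sum_{k\geq1}(k+1)\,|u_{k+1}|_k\,s^k.
\]
The components of $y$, $u$, $D_xu$ and $D_yu$ are majorized by $s$, $sA$, $3sA$ and $A$, respectively. Expand $R$ in powers of $(y,w)$, replace each coefficient by its norm $\|\cdot\|_1$, and substitute $s$, $sb$, $3sb$ and $b$ for the components of $y$, $w_0$, $w_x$ and $w_y$. The result is a convergent series $Q(s,b)$ with non-negative coefficients, which lies in the ideal $(s,b^2)$. By \eqref{eq:step},
\[
A\ll C\,Q(s,A).
\]
By the implicit function theorem, $b=C\,Q(s,b)$ has a convergent solution $b(s)$ with $b(0)=0$. The coefficient of $s^k$ in $Q(s,A)$ is a polynomial with non-negative coefficients in the coefficients of $A$ of degree less than $k$. So $A\ll b$, by induction. Hence $\|u_k\|_{1/2}$ grows at most exponentially, and $u$ converges.
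\end{proof}

\begin{remark}
If $F$ depends analytically on parameters, then so does the solution. Indeed, the parameters can be adjoined to the variables $x$, both here and in Lemma \ref{lem:koszul}.
\end{remark}

\subsection*{Local isomorphisms}

For the rest of this section, $\pi$ and $\pi'$ are Poisson germs with $\pi'\equiv\pi\bmod I$. Note that a map $\Phi\equiv\id\bmod I^2$ is a local diffeomorphism, and that it acts trivially on each $\K^j_k$.

\begin{proposition}\label{prop:local}
There is a germ of a Poisson diffeomorphism $\Phi:(M,\pi)\to(M,\pi')$ with $\Phi\equiv\id\bmod I^2$.
\end{proposition}
\begin{proof}
Write $\Phi=\id+Y$. We apply Proposition \ref{prop:conv}, with $j=l=2$, to
\[
F[Y]^{pq}:=\pi'^{pq}(z+Y)-\{z^p+Y^p,z^q+Y^q\}_{\pi}.
\]
Condition a) holds because $F[0]=\pi'-\pi$. The derivative in b) is $\{y_a,z^p\}v^q-\{y_a,z^q\}v^p$, as required. For c), let $Y\in I^2\X^1$ and $F[Y]\in I^k\X^2$. Since $F[Y]=(\pi'-\Phi_*\pi)\circ\Phi$, the bivector $\gamma=\Phi_*\pi-\pi'$ lies in $I^k\X^2$ and has the same class as $-F[Y]$. Both $\pi'$ and $\pi'+\gamma$ are Poisson, so
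\[
2[\pi',\gamma]=-[\gamma,\gamma]\in I^{2k-1}\X^3\subset I^k\X^3.
\]
By \eqref{eq:symbol}, the class of $\gamma$ is a cycle.
\end{proof}

\subsection*{The canonical bimodule}

The map $\Phi$ is not unique, and the polydiscs used to construct it are not compatible with group actions. In order to globalize, we replace $\Phi$ by an object which involves no choices.

We recall the local theory of symplectic realizations \cite[\S9]{We83}, \cite{CDW}. There is a symplectic germ $\Sigma$ of dimension $2m$, with a Poisson submersion $\bs:\Sigma\to(M,\pi)$ and a Lagrangian section $\varepsilon$ of $\bs$. The triple $(\Sigma,\bs,\varepsilon)$ is unique up to a unique isomorphism. The symplectic orthogonals to the fibres of $\bs$ are tangent to the fibres of an anti-Poisson submersion $\bt:\Sigma\to(M,\pi)$ with $\bt\varepsilon=\id$. All of this is analytic. Indeed, flowing from $\varepsilon(z)$ along the Hamiltonian vector field of $\bs^*\langle p,\cdot\rangle$ defines coordinates $(z,p)$ on $\Sigma$, in which $\bs$ and the symplectic form are expressed through the Hamiltonian flows of linear functions on $M$.

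\begin{definition}
A \textbf{bimodule} at a point of $P$ is a symplectic germ $(S,\omega)$ of dimension $2m$, together with:
\begin{enumerate}[a)]
\item a Poisson submersion $\bs:S\to(M,\pi)$ and an anti-Poisson submersion $\bt:S\to(M,\pi')$, with symplectically orthogonal fibres;
\item a class modulo $I^2$ of maps $\sigma:M\to S$ with $\bt\sigma\equiv\id\bmod I^2$, which contains a Lagrangian section of $\bs$. We call it the \textbf{marking}.
\end{enumerate}
\end{definition}

By a), we have
\[
\bs^!\Gr(\pi)=\ker\dd\bs+\mathcal{R}_{\omega}(\ker\dd\bt),\qquad\bt^!\Gr(\pi')=\ker\dd\bt+\mathcal{R}_{-\omega}(\ker\dd\bs).
\]
So $\bt^!\Gr(\pi')=\mathcal{R}_{-\omega}\bs^!\Gr(\pi)$, and every section $\sigma$ of $\bs$ satisfies
\begin{equation}\label{eq:gauge}
(\bt\sigma)^!\Gr(\pi')=\mathcal{R}_{-\sigma^*\omega}\Gr(\pi).
\end{equation}
In particular, $\bt\sigma$ is a Poisson diffeomorphism for every Lagrangian section $\sigma$ in the marking. For $\Sigma$ there is a converse.

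\begin{lemma}\label{lem:lift}
Let $\Psi\equiv\id\bmod I^2$ be a Poisson automorphism of the germ $(M,\pi)$. Then $\Psi=\bt\sigma$ for a Lagrangian section $\sigma\equiv\varepsilon\bmod I^2$ of $\bs:\Sigma\to M$. If $\Psi$ depends analytically on parameters, then so does $\sigma$.
\end{lemma}
\begin{proof}
Identify $\Sigma$ symplectically with the germ of $T^*M$, so that $\varepsilon$ is the zero section. For $H\in I^3$, the map
\[
\sigma_H:=\dd H\circ(\bs\circ\dd H)^{-1}
\]
is a Lagrangian section of $\bs$, and $\sigma_H\equiv\varepsilon\bmod I^2$. We apply Proposition \ref{prop:conv}, with $j=1$ and $l=3$, to
\[
F[H]:=\pm\big(\bt\circ\dd H-\Psi\circ\bs\circ\dd H\big)=\pm(\bt\sigma_H-\Psi)\circ(\bs\circ\dd H).
\]
Condition a) holds because $F[0]=\pm(\id-\Psi)$.

Along the zero section, $\dd\bt-\dd\bs$ vanishes on $TM$ and sends $X_{\bs^*f}$ to $-X_f$. The vertical component of $X_{\bs^*f}$ is $\pm\dd f$. So $\dd\bt-\dd\bs$ equals $\mp\pi^{\sharp}$ on vertical vectors. Since $\dd\Psi\equiv\id\bmod I$, condition b) holds for one choice of sign.

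For c), let $H\in I^3$ and $F[H]\in I^k\X^1$. We may assume $k\geq2$, since $F[H]$ always lies in $I^2\X^1$. Write the Poisson automorphism $\Psi^{-1}\bt\sigma_H$ as $\id+Y$. Then $Y\in I^k\X^1$ has the same class as $\pm F[H]$. Expanding the equation which says that $\id+Y$ is Poisson gives $\Lie_Y\pi\in I^{2k-2}\X^2\subset I^k\X^2$. By \eqref{eq:symbol}, the class of $Y$ is a cycle.
\end{proof}

\begin{proposition}\label{prop:bimodule}
At each point of $P$ there is a bimodule, and any two are related by a unique isomorphism.
\end{proposition}
\begin{proof}
For $\Phi$ as in Proposition \ref{prop:local}, $\Sigma_{\Phi}:=(\Sigma,\bs,\Phi\bt,\varepsilon)$ is a bimodule.

Let $S$ be any bimodule, with legs $\bs_S$ and $\bt_S$, and let $\sigma$ be a Lagrangian section in its marking. Then $(S,\bs_S,\sigma)\simeq(\Sigma,\bs,\varepsilon)$. Under this isomorphism, $\bt_S$ and $\bt$ have the same fibres. So $S\simeq\Sigma_{\Phi}$, with $\Phi=\bt_S\sigma$. Now take $S=\Sigma_{\Phi_1}$, and let $\sigma$ be the section given by Lemma \ref{lem:lift} for $\Psi=\Phi_1^{-1}\Phi_2$. We obtain $\Sigma_{\Phi_1}\simeq\Sigma_{\Phi_2}$. Hence all bimodules are isomorphic.

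Let $\chi$ be an automorphism of a bimodule $S$, extended to a connected complex neighborhood of the base point. It fixes $\sigma(P_{\C})$ pointwise and preserves the vector fields $X_{\bs^*f}$ and $X_{\bt^*f}$. The fields $X_{\bt^*f}$ span $\ker\dd\bs$, and the fields $X_{\bs^*f}$ project onto $\im\pi^{\sharp}$. At a point $z\in P_{\C}\setminus Z$, the space $\im\pi^{\sharp}$ is transverse to $P_{\C}$. So the flows of these fields, starting on $\sigma(P_{\C})$, fill a neighborhood of $\sigma(z)$. Thus $\chi$ is the identity on an open set, and therefore everywhere.
\end{proof}

\section{The Darboux--Weinstein theorem}

We can now pass from germs at points to a neighborhood of $P$.

\begin{proof}[Proof of the Main Theorem]
Let $G$ be the compact group, possibly trivial. We shrink neighborhoods of $P$ without further mention.

\emph{Gluing.} A representative of a bimodule at $p$ is a bimodule at all nearby points of $P$. By Proposition \ref{prop:bimodule}, these local bimodules are identified on overlaps by unique isomorphisms, which therefore satisfy the cocycle condition. After the usual shrinking of a locally finite cover, as in the construction of complexifications \cite{WB}, they glue to an analytic symplectic manifold $(S,\omega)$. It contains a closed copy of $P$, and it carries maps $\bs,\bt:S\to M$ and a marking at each point of $P$.

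\emph{The group action.} Let $g\in G$. If $(S,\bs,\bt,\sigma)$ is a bimodule at $p$, then $(S,g\bs,g\bt,\sigma g^{-1})$ is a bimodule at $gp$. So there is a unique germ of a symplectomorphism $\tilde{g}$ of $S$ along $P$ such that
\[
\bs\tilde{g}=g\bs,\qquad\bt\tilde{g}=g\bt,\qquad\tilde{g}\sigma\equiv\sigma g\mod I^2.
\]
By uniqueness, $g\mapsto\tilde{g}$ respects products. In charts $\Sigma_{\Phi_1}$ and $\Sigma_{\Phi_2}$, the map $\tilde{g}$ is obtained by applying Lemma \ref{lem:lift} to the analytic family $\Phi_1^{-1}g\Phi_2g^{-1}$ and then following Hamiltonian flows. So it is jointly analytic in $g$ and the point. As $G$ is compact, we obtain an analytic action on a neighborhood of $P$ in $S$.

\emph{An equivariant section.} Embed $S$ analytically in some $\R^N$. The markings define a global section of $(\Oo/I^2)^N$, which lifts to $\Oo^N$ by Theorem B. Composing with an analytic retraction onto $S$ gives a map $\sigma_0:M\to S$ which belongs to all the markings. Fix an invariant analytic metric on $S$. Let $\sigma_1(z)$ be the center of mass of the points $g^{-1}\sigma_0(gz)$, that is, the unique nearby solution $q$ of
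\[
\int_G\exp_q^{-1}\big(g^{-1}\sigma_0(gz)\big)\,\dd g=0.
\]
The map $\sigma_1$ is equivariant. The choice $q=\sigma_0(z)$ solves the equation modulo $I^2$. So, by the implicit function theorem, $\sigma_1$ is analytic and $\sigma_1\equiv\sigma_0\bmod I^2$. Then $\sigma:=\sigma_1\circ(\bs\sigma_1)^{-1}$ is an equivariant section of $\bs$ which belongs to all the markings. Put
\[
\Phi_0:=\bt\sigma,\qquad B:=\sigma^*\omega.
\]
The map $\Phi_0\equiv\id\bmod I^2$ is an equivariant diffeomorphism around $P$. By \eqref{eq:gauge},
\[
\Gr(\Phi_0^*\pi')=\mathcal{R}_{-B}\Gr(\pi).
\]

\emph{A primitive for $B$.} Locally, $S$ is $T^*M$ and $\sigma$ is congruent to the zero section modulo $I^2$. Pulling back the Liouville form gives local primitives of $B$ in $I^2\Omega^1$. Near $p\in P$, two such primitives differ by $\dd H\in I^2\Omega^1$, for a unique $H$ with $H(p)=0$. This function is constant on $P_{\C}$, so $H\in I$. By Lemma \ref{lem:functions}, $H\in I^3$. These functions form a \v{C}ech $1$-cocycle on $P$ with values in $I^3$. It is a coboundary, by Theorem B applied to the neighborhoods of $P$. Correcting the local primitives and averaging, we obtain an invariant form $\alpha\in I^2\Omega^1$ with $\dd\alpha=B$ around $P$.

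\emph{The Moser argument.} The form $B$ vanishes at the points of $P$. So, around $P$, $\mathcal{R}_{-\tau B}\Gr(\pi)$ is the graph of an invariant Poisson structure $\pi_{\tau}$ for all $\tau\in[0,1]$. The invariant vector field $\pi_{\tau}^{\sharp}\alpha$ lies in $I^2\X^1$. Hence its flow $\psi_{\tau}$ exists around $P$ up to time one, and $\psi_{\tau}\equiv\id\bmod I^2$. By the Poisson version of Moser's lemma \cite[Lemma 4]{FM17}, $\psi_1$ sends $\pi_0=\pi$ to $\pi_1=\Phi_0^*\pi'$. The map $\Phi:=\Phi_0\circ\psi_1$ has the required properties.
\end{proof}

The hypothesis can be weakened. It is enough that the equations of $P$ have the same Hamiltonian vector fields along $P$ for $\pi$ and $\pi'$, and that $\pi$ and $\pi'$ induce the same Dirac structure on $P_{\C}\setminus Z$. This gives a singular version of the uniqueness of coisotropic embeddings \cite{Go,CZ,Ge}.

\begin{proposition}\label{prop:dirac}
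In the Main Theorem, replace the condition $\pi'\equiv\pi\bmod I$ by the following conditions on $\gamma:=\pi'-\pi$:
\begin{equation}\label{eq:dirac}
\gamma^{\sharp}\dd y_a\equiv0\quad(1\leq a\leq r),\qquad\gamma\wedge X_{y_1}\wedge\cdots\wedge X_{y_r}\equiv0\mod I.
\end{equation}
Then the conclusion holds with $\Phi\equiv\id\bmod I$.
\end{proposition}
\begin{proof}
The class of $\gamma$ in $\K^2_0$ is a cycle. By \eqref{eq:symbol}, $Y\mapsto\Lie_Y\pi$ defines a morphism of coherent sheaves $I\X^1\to\X^2/I\X^2$. By Lemma \ref{lem:koszul}, $\gamma$ is a section of its image. Theorem B and averaging give an invariant vector field $Y\in I\X^1$ with $\Lie_Y\pi+\gamma\in I\X^2$. The first condition in \eqref{eq:dirac} implies that $\Lie_Y\gamma\in I\X^2$. The flow $\varphi_{\tau}$ of $Y$ fixes $P_{\C}$ pointwise, so
\[
\frac{\dd}{\dd\tau}\varphi_{\tau}^*(\pi+\tau\gamma)=\varphi_{\tau}^*\big(\Lie_Y\pi+\gamma+\tau\Lie_Y\gamma\big)
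\]
vanishes on $P_{\C}$. Hence $\varphi_1^*\pi'\equiv\pi\bmod I$, and the Main Theorem applies. For germs, use Proposition \ref{prop:local} instead.
\end{proof}

\subsection*{Sharpness of the hypotheses}

Both examples below are Hamiltonian circle spaces. So they show that the hypotheses of Theorem \ref{thm:ham} are needed as well.

\begin{example}\label{ex:two}
For any analytic function $f$ with $f(0)=0$, consider the Poisson structure on $\R^3$ given by
\[
\{y,x_1\}=x_2,\qquad\{y,x_2\}=-x_1,\qquad\{x_1,x_2\}=f(y).
\]
All these structures agree along the plane $y=0$, which is $2$-transverse. For $f=y$, $f=-y$ and $f=0$, they are the linear Poisson structures of $\mathfrak{so}(3)$, $\mathfrak{sl}_2(\R)$ and $\mathfrak{e}(2)$. These are pairwise non-isomorphic around the origin.
\end{example}

\begin{example}\label{ex:smooth}
On $\C^2\times\R\times\R^2$, with coordinates $(z,t,v)$, let $\pi$ be the standard non-degenerate Poisson structure of the first factor. The hypersurface $P=\{t=|z|^2\}$ is $4$-transverse. Let $f$ be a smooth function which vanishes exactly for $t\geq0$. Then $\pi'=\pi+f(t)\,\partial_{v_1}\wedge\partial_{v_2}$ is a smooth Poisson structure which agrees with $\pi$ to infinite order along $P$. It has rank six at points arbitrarily close to the origin, whereas $\pi$ has rank four.
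\end{example}

\subsection*{Related arguments}

Without the estimates, Lemma \ref{lem:koszul} is a division lemma of de Rham--Saito type \cite{Sa}. Its proof by Laurent series goes back to Cartan \cite{Ca38}. The idea of combining division on a scale of polydiscs with a majorant argument is due to Malgrange \cite{Ma}. The principle that the Jacobi identity determines the dependence on the moment map, up to gauge, appears in the classification of dynamical $r$-matrices by Etingof and Schiffmann \cite{ES}. When $Z$ is empty, the covectors $\theta^a$ in the proof of Lemma \ref{lem:koszul} exist along all of $P$, and they play the role of the principal connection in \cite{FM23}.

\section{The case of a Hamiltonian action}

Consider a Hamiltonian space as in Theorem \ref{thm:ham}. The Hamiltonian flow of a smooth invariant function preserves $P=\mu^{-1}(0)$. So the bracket descends to the restrictions to $P$ of smooth invariant functions, as in the symplectic case \cite{SL}. This is what we mean by the bracket on $P/G$.

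Let $I$ be generated by the components $y_1,\ldots,y_r$ of $\mu$, where $r=\dim G$. The vector fields $X_{y_a}$ generate the infinitesimal action. So (H2) says that $P$ is $3$-transverse.

\begin{proof}[Proof of Theorem \ref{thm:ham}]
For a), we check \eqref{eq:dirac} for $\gamma=\pi'-\pi$. The first condition holds because $\gamma^{\sharp}\dd y_a=0$.

Let $P^{\circ}\subset P$ be the set of points with finite stabilizer. It is an invariant submanifold of codimension $r$ in $M$, and $\gamma$ is tangent to it. On the dense subset of $P^{\circ}$ where the orbit type is locally constant, the differentials of smooth invariant functions span the annihilator of the orbit in $T^*P^{\circ}$. Since the reduced brackets agree, $\gamma$ vanishes on this annihilator. Hence
\[
\gamma\wedge X_{y_1}\wedge\cdots\wedge X_{y_r}=0\quad\text{on }P^{\circ}.
\]
By analytic continuation, the same holds on $P_{\C}$ around each point of $P^{\circ}$. By (H1), such points accumulate at every $p\in P$. The germ of $P_{\C}$ at $p$ is irreducible, so the identity holds on all of it. This is the second condition.

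Proposition \ref{prop:dirac} gives an equivariant Poisson diffeomorphism $\Phi\equiv\id\bmod I$. Both $\mu$ and $\mu\circ\Phi$ are moment maps for the action on $(M,\pi)$. So the components of their difference are Casimirs which lie in $I$. They vanish around $P$, by Lemma \ref{lem:functions}.

For b), choose an equivariant analytic retraction $q$ of a neighborhood of $P$ onto $P$. Around $P$, the map $(q,\mu)$ identifies $M$ equivariantly with $P\times\g^*$, and $\mu$ with the second projection. Now apply a).
\end{proof}

\begin{example}
Let $G$ be a torus and let $0$ be a regular value. By the slice theorem, $Z$ is locally the union of the complexified fixed sets of finitely many circle subgroups. These have even codimension. So (H1) and (H2) hold exactly when no circle subgroup has a fixed component of codimension $0$ or $2$ in $P$.

For the maximal torus acting on $\mathfrak{su}(n)^*$, the level $P$ consists of the matrices with zero diagonal. The points fixed by a circle are block diagonal matrices, which form a subspace of codimension at least $2(n-1)$. So for $n\geq3$ the Poisson structure is determined around $P$, including at the origin, by the reduced bracket. For $n=2$ it is not, by Example \ref{ex:two}.
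\end{example}

\subsection*{Linearization around Lagrangian submanifolds}

Let $P$ be a coisotropic submanifold. Its conormal bundle is a Lie algebroid, so its normal bundle carries a fibrewise linear Poisson structure $\pi_{\mathrm{lin}}$. One calls $\pi$ \emph{linearizable} around $P$ if it is isomorphic to $\pi_{\mathrm{lin}}$ around $P$, by a map which fixes $P$ pointwise.

Choose an analytic tubular neighborhood and local fibrewise linear coordinates $y_a$. Then
\begin{equation}\label{eq:beta}
\pi|_P=\sum_a\frac{\partial}{\partial y_a}\wedge\xi_a+\beta,\qquad\pi_{\mathrm{lin}}|_P=\sum_a\frac{\partial}{\partial y_a}\wedge\xi_a,
\end{equation}
where the $\xi_a$ and $\beta$ are tangent to $P$. At a point where the $\xi_a$ are independent, let $W\subset T^*P$ be their annihilator. There we have
\begin{equation}\label{eq:rank}
TP\cap\im\pi^{\sharp}=\operatorname{span}(\xi_a)+\beta^{\sharp}(W),\qquad\operatorname{rank}\pi=2r+\operatorname{rank}(\beta|_W).
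\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:lag}]
The $\xi_a$ are independent on a dense subset of $P$. By \eqref{eq:rank}, the Lagrangian condition gives $\beta|_W=0$ on this subset. So $\beta\wedge\xi_1\wedge\cdots\wedge\xi_r=0$ on $P$. By \eqref{eq:beta}, Proposition \ref{prop:dirac} applies to $\pi'=\pi_{\mathrm{lin}}$.
\end{proof}

The unit section of a Poisson groupoid is Lagrangian (see \cite{Sm}). So an analytic Poisson groupoid with Lie bialgebroid $(A,A^*)$ is linearizable around its units whenever the complexified anchor of $A^*$ is injective outside codimension three.

\subsection*{Linearization around zeros}

Let $\pi$ be a real or complex analytic Poisson germ at a zero, and let $\fs\ltimes\fr$ be a Levi decomposition of its isotropy Lie algebra. By Zung's theorem \cite[Theorem 1.1]{Zu}, there are analytic coordinates $(y,x)\in\fs^*\times\fr^*$ in which the brackets $\{y_a,y_b\}$ and $\{y_a,x_i\}$ are those of the linear part of $\pi$. We then say that $\pi$ is in \emph{Levi form}.

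In Levi form, $y$ is a moment map for the linear action of $\fs$, with zero level $P=\fr^*$. The \emph{reduced bracket} of two $\fs$-invariant polynomials $f,g$ on $\fr^*$ is the germ $\{f,g\}|_{y=0}$. The submanifold $P$ is $3$-transverse exactly when
\begin{equation}\label{eq:large}
\operatorname{codim}\{v\in\fr^*_{\C}\ |\ (\fs_{\C})_v\neq0\}\geq3.
\end{equation}
Conditions of this kind are familiar from the theory of large representations \cite{Sch}.

\begin{proposition}\label{prop:levi}
Assume \eqref{eq:large}. Two Poisson germs in Levi form on $\fs^*\times\fr^*$ with the same reduced bracket are analytically isomorphic.
\end{proposition}
\begin{proof}
The difference $\gamma$ of the two structures satisfies $\gamma^{\sharp}\dd y_a=0$. Since $\fs$ is semisimple, every invariant rational function on $\fr^*_{\C}$ is a quotient of invariant polynomials. By Rosenlicht's theorem, the differentials of invariant polynomials therefore span $W$ at a generic point. So $\gamma|_W=0$ generically on $P$, and \eqref{eq:dirac} holds.
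\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:rank}]
Put $r=\dim\fs$. Clearly i) implies ii). Since $\fr$ is abelian, every term of the linear part of $\pi$ contains a factor $\partial/\partial y_a$. So its $(r+1)$-st exterior power vanishes. Hence ii) implies that $\pi^{r+1}$ has zero Taylor series, which gives iii).

Assume iii), and put $\pi$ in Levi form. By \eqref{eq:rank}, $\beta|_W=0$ generically on $P$, so the reduced bracket is zero. The same is true for the linear part of $\pi$, and Proposition \ref{prop:levi} gives i).
\end{proof}

\begin{example}
Let $\fs=\mathfrak{so}(n)$ act on the sum $\fr$ of $N$ copies of $\R^n$, where $N\geq n\geq3$. A complex $n\times N$ matrix has non-zero stabilizer exactly when its rank is at most $n-2$. Such matrices form a set of codimension $2(N-n+2)\geq4$. So Corollary \ref{cor:rank} applies to $\fs\ltimes\fr$, and to all other real forms of its complexification.
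\end{example}

\section{Existence and generic sections}

\subsection*{Prescribing the values along $P$}

On $P_{\C}\setminus Z$, the graph of a bivector field $\sigma$ pulls back to a Lagrangian subbundle of $TP_{\C}\oplus T^*P_{\C}$. Condition \eqref{eq:constraint} says that this subbundle is a Dirac structure.

\begin{proof}[Proof of Theorem \ref{thm:exist}]
We use the complex $(\K,\partial)$ of $\sigma$. For $v\in I\X^2$, we have $[v,v]\in I\X^3$, so \eqref{eq:symbol} gives
\[
[\sigma+v,\sigma+v]\equiv[\sigma,\sigma]\pm2\,\partial v\mod I.
\]
This shows that \eqref{eq:constraint} is necessary.

Conversely, \eqref{eq:constraint} says that the class of $[\sigma,\sigma]$ in $\K^3_0$ is a cycle. We use Lemma \ref{lem:koszul} with $j=3$ and $c=4$. After adding an element of $I\X^2$ to $\sigma$, we may assume that $[\sigma,\sigma]\in I\X^3$. Now apply Proposition \ref{prop:conv}, with $j=3$ and $l=2$, to
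\[
F[u]:=\pm\tfrac12[\sigma+u,\sigma+u].
\]
Condition a) has just been arranged, and b) holds for one choice of sign. Condition c) follows from the identity $[\sigma+u,[\sigma+u,\sigma+u]]=0$ and from \eqref{eq:symbol}, applied to the bivector $\sigma+u$.
\end{proof}

By Proposition \ref{prop:local}, the resulting Poisson germ is unique up to a diffeomorphism congruent to the identity modulo $I^2$.

\subsection*{A Lefschetz theorem}

Let $\pi$ be a holomorphic Poisson germ at $0\in\C^m$. Denote by $M_{2k}$ the set where it has rank exactly $2k$.

\begin{proposition}\label{prop:generic}
Let $1\leq r\leq m-3$. Assume that
\[
\operatorname{codim}M_{2k}+\max(0,2k-r+1)\geq3
\]
whenever $M_{2k}$ is non-empty. Then, for almost every polynomial map $q:\C^{m-r}\to\C^r$ of degree at most two with $q(0)=0$, the graph of $q$ is $3$-transverse at the origin. Hence every Poisson germ which agrees with $\pi$ at the points of this graph is isomorphic to $\pi$.
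\end{proposition}
\begin{proof}
Among the subspaces of codimension $r$ of $\C^m$, those which are not transverse to a given subspace of dimension $2k$ form a set of codimension $\max(0,2k-r+1)$. So the pairs consisting of a point and a subspace not transverse to the leaf through it form an analytic set of codimension at least three in the Grassmann bundle. The map
\[
(q,x)\longmapsto\big((x,q(x)),\ \operatorname{graph}\dd_xq\big)
\]
is a submersion into this bundle for $x\neq0$. Hence the preimage of that set has codimension at least three. Write the preimage as a countable union of manifolds, and apply Sard's theorem to their projections to the space of maps $q$. For almost every $q$, the tangency locus has dimension at most $m-r-3$ outside the origin. Since $m-r\geq3$, adding the origin does not affect this bound. The last claim is Proposition \ref{prop:local}.
\end{proof}

For $r=1$, the inequality says that $M_0$ has codimension at least three and that $M_2$ has codimension at least one. Both hold under the assumptions of Corollary \ref{cor:lef}, which also force $m\geq4$. This proves that corollary.

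\end{document}
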